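# Sarnak's conjecture for systems of polynomial complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Möbius and Liouville functions are orthogonal, with ordinary averages, to every sequence of polynomial word complexity. More generally, it suffices that covering numbers in the mean metric grow polynomially. No assumption is made on invariant measures. In particular, Sarnak's conjecture holds for every interval exchange transformation, every morphic sequence, and every Hölder skew product on a torus over a rotation.

## 1. Introduction

Let $\mathcal A$ be a uniformly bounded, shift-invariant family of sequences $\mathbb N\to\mathbb C$. Its *words* of length $n$ are the vectors $(a(1),\dots,a(n))$ with $a\in\mathcal A$. Let $\operatorname{cov}(n,\delta)$ be the least number of sets of diameter at most $\delta$, in the metric $\frac1n\sum_i|w_i-w_i'|$, needed to cover these words. We say that $\mathcal A$ has *polynomial complexity* if
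$$\limsup_{n\to\infty}\frac{\log\operatorname{cov}(n,\delta)}{\log n}<\infty\qquad\text{for every }\delta>0.\tag{P}$$
The exponent may depend on $\delta$. A system $(\Omega,T)$ satisfies (P) if the family $\mathcal A_F=\{(F(T^nx))_{n\ge1}:x\in\Omega\}$ does for every continuous $F$.

Downarowicz and Kasjan [DK, Theorem 4.1 and Corollary 4.2] showed that Sarnak's conjecture lifts to strictly ergodic isomorphic extensions. They deduced it for such extensions of compact group rotations, including regular Toeplitz systems. For these systems $\operatorname{cov}(n,\delta)$ is bounded in $n$ (see §6). We replace boundedness by polynomial growth of any degree.

**Theorem 1.** *Let $f$ be the Möbius function $\mu$ or the Liouville function $\lambda$, and let $\mathcal A$ satisfy* (P). *Then*
$$\lim_{X\to\infty}\ \sup_{a\in\mathcal A}\Big|\frac1X\sum_{n\le X}f(n)a(n)\Big|=0.$$
*Moreover, for each $0<\theta<1$, uniformly for integers $X^\theta\le J\le X$,*
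$$\frac1X\sum_{m\le X}\ \sup_{a\in\mathcal A}\Big|\frac1J\sum_{n\le J}f(m+n)a(n)\Big|\longrightarrow0.$$

**Corollary 2.** *The following satisfy* (P), *and hence Sarnak's conjecture, uniformly in the initial point.*

1. *Every subshift with $n^{O(1)}$ words of length $n$. This includes all subshifts of linear complexity and those generated by morphic sequences.*
2. *Every interval exchange transformation, with observables continuous on the closed interval.*
3. *Every system on a compact metric space of finite upper box dimension such that $d(T^nx,T^ny)\le Cn^Cd(x,y)^\gamma$ for all $n\ge1$, with fixed $C,\gamma>0$. This includes all maps*
$$(x_1,\dots,x_s)\mapsto\big(x_1+\alpha,\ x_2+h_1(x_1),\ \dots,\ x_s+h_{s-1}(x_1,\dots,x_{s-1})\big)$$
*of $\mathbb T^s$, with arbitrary $\alpha$ and Hölder continuous $h_i$.*
4. *Equicontinuous systems, and all factors, finite products and uniquely ergodic isomorphic extensions of topological systems satisfying* (P).

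### Previous results

- **Ordinary averages.** Huang, Wang and Ye [HWY] proved the conjecture when every invariant measure has subpolynomial measure complexity. This means covering numbers $o(n^\tau)$ along a subsequence, for every $\tau>0$. It includes all Jewett–Krieger models of rotations.
- **Logarithmic averages.** Frantzikinakis and Host [FH] treated zero-entropy systems with countably many ergodic measures, and hence linear word complexity. McNamara [Mc] reached word complexity $o(n^2)$. Huang, Xu and Ye [HXY] treated sublinear mean measure complexity.
- **Sign patterns.** Matomäki, Radziwiłł, Tao, Teräväinen and Ziegler [MRTTZ, Theorem 1.9] proved that $\lambda$ itself has superpolynomial word complexity. This does not exclude correlation with a sequence of polynomial complexity.
- **Particular classes.** The conjecture was known for automatic sequences [Mü], almost every interval exchange [KLR], and $C^{1+\varepsilon}$ skew products on $\mathbb T^2$ [dF]. For general Lipschitz skew products on $\mathbb T^2$, the logarithmic version was known [We].
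- **Two-point correlations.** The recent ordinary two-point Chowla and Elliott theorem [O] handles systems with singular spectrum by a standard spectral argument. That argument does not cover even linear complexity, which allows Lebesgue spectrum. We do not use [O].

To my knowledge, Theorem 1 is new already for linear word complexity. For general polynomial complexity it is new even with logarithmic averages.

The measure-theoretic hypotheses of [HWY] and [FH] are not special cases of (P). Replacing $\limsup$ by $\liminf$ in (P) would prove the full logarithmic Sarnak conjecture, by [HXY, Theorem 1.1].

### Method

Suppose that $f$ correlates with $a$ on $[1,X]$. By multiplicativity, $f$ then follows $a$ along the multiples of each prime $p\approx P$, at scale $PX$. We show that polynomial complexity forces $f$ to follow words of $a$ along *typical* residue classes modulo $p$ as well. This contradicts the local Gowers uniformity proved in [MRTTZ].

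Several ideas come from earlier work. The Turán–Kubilius inequality is used as in the Daboussi–Kátai criterion. Removing divisibility conditions by concentration comes from Tao's entropy decrement argument [T] and the sign-pattern argument of [MRTTZ]. Passing local structure to larger scales was developed for phases by Walsh [Wa]; see also Pilatte [Pi]. The main new step is Lemma 6, which does this for words with no algebraic structure.

## 2. Notation and cited results

Fix $f\in\{\mu,\lambda\}$, extended by zero to $\mathbb Z$. Write $[N]=\{1,\dots,N\}$. For real sequences on $\mathbb Z$ and real $Z\ge1$, put
$$\langle u,v\rangle_Z=\frac1Z\sum_{1\le n\le Z}u(n)v(n),\qquad \|u\|_Z^2=\langle u,u\rangle_Z,\qquad D_du(n)=u(dn).$$

For real $n\ge1$, let $\mathcal W_u(n)$ be the set of vectors $(u(m+1),\dots,u(m+\lceil n\rceil))$ with $m\in\mathbb Z$, and let $c_u(n)=|\mathcal W_u(n)|$. The function $c_u$ is nondecreasing, and for positive integers $d$,
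$$c_u(dn)\le c_u(n)^d,\qquad c_{D_du}(n)\le c_u(dn).\tag{1}$$

An average $\mathbb E_{q\in\mathcal Q}$ over a set of primes always has weights proportional to $1/q$. We write $p\sim P$ for the primes in $(P,2P]$.

Besides the estimates of Chebyshev and Mertens, we use the following results.

**(A) Turán–Kubilius.** If $\mathcal Q$ is a nonempty set of primes at most $\sqrt Z$ and $|\phi|\le4$, then
$$\mathbb E_{q\in\mathcal Q}\ \frac qZ\sum_{n\le Z/q}\phi(qn)=\frac1Z\sum_{n\le Z}\phi(n)+O\Big(\Big(\sum_{q\in\mathcal Q}\frac1q\Big)^{-1/2}\Big).$$

**(B) The large sieve.** For complex numbers $b_1,\dots,b_J$,
$$\sum_{\substack{q\le Q\\ q\text{ prime}}}\ \sum_{h=1}^{q-1}\Big|\sum_{n\le J}b_ne^{2\pi ihn/q}\Big|^2\le(J+Q^2)\sum_{n\le J}|b_n|^2.$$

**(C) The generalized von Neumann inequality** ([TV, Lemma 11.4], after a linear change of variables). Let $q>t+1$ be prime, and let $\ell_0,\dots,\ell_t$ be pairwise linearly independent linear forms on $(\mathbb Z/q\mathbb Z)^2$. If $|F_i|\le1$ for all $i\ne j$, then for $s\ge t\ge1$,
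$$\Big|q^{-2}\sum_{x}\prod_iF_i(\ell_i(x))\Big|\le\|F_j\|_{U^s(\mathbb Z/q\mathbb Z)}.$$

In the next two statements, $U^s[Q]$ is the normalized Gowers norm on $[Q]$, and $s\ge3$ is fixed.

**(D) Local uniformity** ([MRTTZ, Theorem 1.5 and Corollary 1.6], summed dyadically). For fixed $\theta>0$, uniformly for $Y^\theta\le Q\le Y^{1/2}$,
$$\frac1Y\sum_{y\le Y}\|f(y+\cdot)\|_{U^s[Q]}=o(1)\qquad(Y\to\infty).$$
The non-pretentiousness condition in that theorem depends only on values at primes, so it covers both $\lambda$ and $\mu$.

**(E) Uniformity of the primes** (Green–Tao–Ziegler; stated in this form in [TT, Theorem 1.3(iii)]). Let $\Lambda$ be the von Mangoldt function, and let $\Lambda_z(d)=\prod_{p<z}\frac p{p-1}1_{p\nmid d}$. Then
$$\lim_{z\to\infty}\limsup_{Q\to\infty}\|\Lambda-\Lambda_z\|_{U^s[Q]}=0.$$

## 3. A transfer theorem

In this section $X$ tends to infinity through an arbitrary infinite set of integers. The number $H=H(X)$ is a power of two, with $H\to\infty$ and $H=X^{o(1)}$. Constants denoted by $B$, $C$ or $K$, with or without indices, are independent of $X$. Implied constants are absolute unless indicated, and $X$ is always large.

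**Theorem 3.** *For each $0<\varepsilon<1/2$ there is an integer $B=B(\varepsilon)$ with the following property. Fix $k$ and $C_0$. Let $a=a_X:\mathbb Z\to[-1,1]$ be supported on $[X]$ and satisfy $c_a(H^B)\le H^{C_0}$. Then for infinitely many $X$ there is an integer $P\in[H,H^B]$ such that, with $Y=2PX$,*
$$|\langle f,a\rangle_X|\le2\Gamma+O(\sqrt\varepsilon),$$
*where*
$$\Gamma=\mathbb E_{p\sim P}\ \frac1Y\sum_{y\le Y}\ \max_{w\in\mathcal W_a(k)}\Big|\frac1k\sum_{i=1}^kw_if(y+ip)\Big|.$$

### 3.1. Parameters

Choose integers $B_1,B_2,B_3$ and a number $\eta$, in the order shown, with
$$\log B_1\ge2\varepsilon^{-2},\qquad \eta=\varepsilon^2/B_1,\qquad\log B_2\ge2\eta^{-2},\qquad B_3\ge B_2/\eta.$$
Put
$$B=2B_1B_3,\qquad R=H^{B_3},\qquad L=H^B=R^{2B_1}.$$
Let $\mathcal P$ be the set of primes in $(H,H^{B_2}]$, and $\mathcal R$ the set of primes in $(R,\sqrt L]$. These sets are disjoint. Their reciprocal sums are at least $\eta^{-2}$ and $\varepsilon^{-2}$ respectively. We abbreviate $\mathbb E_{r\in\mathcal R}$ to $\mathbb E_r$.

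For a prime $q$ we have $f(qn)=-f(n)$ unless $q\mid n$. Apply (A) to $fu$ and to $(f-u)^2$. For $|u|\le1$ and $Z\ge X/L$, this gives
$$\mathbb E_r\langle f,D_ru\rangle_{Z/r}=-\langle f,u\rangle_Z+O(\varepsilon),\tag{2}$$
$$\mathbb E_{p\in\mathcal P}\|f+D_pu\|_{Z/p}^2=\|f-u\|_Z^2+O(\eta).\tag{3}$$

### 3.2. Best approximations of polynomial complexity

For $Z\ge X/L$, let $\mathcal S_C(Z)$ consist of all $u:\mathbb Z\to[-1,1]$ supported on $[1,Z]$ with $c_u(ZL/X)\le H^C$. This set contains $0$. It is compact, because having more than $H^C$ words is an open condition. By (1), whenever the classes are defined,
$$D_d\,\mathcal S_C(Z)\subset\mathcal S_C(Z/d),\qquad\mathcal S_C(Z)\subset\mathcal S_{3C}(Z')\quad(Z\le Z'\le3Z).\tag{4}$$

Define
$$\Delta_C(Z)=\min_{u\in\mathcal S_C(Z)}\|f-u\|_Z^2\in[0,1],\qquad[g]_{C,Z}=\max_{u\in\mathcal S_C(Z)}|\langle g,u\rangle_Z|.$$
By (4),
$$[g]_{C,Z}\le3[g]_{3C,Z'}\qquad(Z\le Z'\le3Z).\tag{5}$$
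We also have
$$[f-v]_{C,Z}^2\le\|f-v\|_Z^2-\Delta_{2C}(Z)\qquad(v\in\mathcal S_C(Z)).\tag{6}$$
To see this, take $u\in\mathcal S_C(Z)$ and put $t=\langle f-v,u\rangle_Z$. The pointwise truncation of $v+tu$ to $[-1,1]$ lies in $\mathcal S_{2C}(Z)$. Its squared distance from $f$ is at most $\|f-v-tu\|_Z^2\le\|f-v\|_Z^2-t^2$.

From now on $P$ denotes a power of two in $[H,H^{B_2})$, and
$$Y=2PX,\qquad N=2PL=YL/X.$$

**Lemma 4.** *There is $C_1$ such that, for every $C_2\ge C_1$, the following holds for infinitely many $X$. There exist $P$ and sequences $v_r:\mathbb Z\to[-1,1]$, for $r\in\mathcal R$, with $c_{v_r}(N/r)\le H^{C_1}$ and*
$$\mathbb E_r[f-v_r]_{C_2,Y/r}\ll\varepsilon,\qquad\mathbb E_r\mathbb E_{p\sim P}[f+D_pv_r]_{C_2,Y/(pr)}\ll\varepsilon.\tag{7}$$

*Proof.* Let $\mathbb E_Z$ be the average in which $\log(X/Z)$ is uniform on $[0,B_1\log R]$. The quantity $\limsup_X\mathbb E_Z\Delta_C(Z)$ is nonincreasing in $C$. Choose $C_1$ for which it is within $\eta$ of its infimum. Given $C_2\ge C_1$, infinitely many $X$ then satisfy
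$$\mathbb E_Z\big(\Delta_{C_1}(Z)-\Delta_{6C_2}(Z)\big)\le3\eta.\tag{8}$$

Fix such an $X$, and let $u_Z$ attain $\Delta_{C_1}(Z)$. We may choose $u_Z$ piecewise constant in $Z$. By (6) and (8),
$$\mathbb E_Z[f-u_Z]_{3C_2,Z}^2\le3\eta.$$

For $p\in\mathcal P$, replacing $Z$ by $Z/p$ changes $\mathbb E_Z\Delta_{6C_2}(Z)$ by at most $\log p/(B_1\log R)\le\eta$. Also $-D_pu_Z\in\mathcal S_{C_1}(Z/p)$. Hence (6), (3) and (8) give
$$\mathbb E_Z\mathbb E_{p\in\mathcal P}[f+D_pu_Z]_{3C_2,Z/p}^2\le\mathbb E_Z\mathbb E_{p\in\mathcal P}\Big(\|f+D_pu_Z\|_{Z/p}^2-\Delta_{6C_2}(Z/p)\Big)\ll\eta.$$
Splitting $\mathcal P$ dyadically, we find $P$ such that $\mathbb E_Z\Phi(Z)\ll\eta$, where
$$\Phi(Z)=[f-u_Z]_{3C_2,Z}^2+\mathbb E_{p\sim P}[f+D_pu_Z]_{3C_2,Z/p}^2.$$

Now take $Z=e^tY/r$, with $t$ uniform on $[0,1]$ and $r$ distributed as in $\mathbb E_r$. Then
$$\log(X/Z)=\log r-\log(2P)-t\in[0,B_1\log R].$$
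The reciprocal sum of the primes $r>R$ in any interval $[x,ex]$ is $O(1/\log R)$. So $\log(X/Z)$ has density $O(1/\log R)$, which is $O(B_1)$ times the uniform density. Since $\Phi\ge0$,
$$\int_0^1\mathbb E_r\Phi(e^tY/r)\,dt\ll B_1\eta=\varepsilon^2.$$
Fix $t$ for which the integrand is $O(\varepsilon^2)$, and put $v_r=u_{e^tY/r}$. The complexity bound holds by construction, and (7) follows from (5) and Cauchy–Schwarz. ∎

### 3.3. Lifting to the larger scale

Let $m$ be uniform on $[Y]$, and write $z_q=-m\bmod q$.

**Lemma 5.** *Let $\mathcal Q$ be $\mathcal R$ or the set of primes $p\sim P$. Fix $C$. Suppose we are given at most $H^C$ systems $(\phi_q)_{q\in\mathcal Q}$ of functions $\phi_q:\mathbb Z/q\mathbb Z\to[-2,2]$, with means $\bar\phi_q$. With probability $1-o(1)$, uniformly in the given systems, all of them satisfy*
$$\big|\mathbb E_{q\in\mathcal Q}(\phi_q(z_q)-\bar\phi_q)\big|\le H^{-1/8}.$$

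*Proof.* Every weight in $\mathbb E_{q\in\mathcal Q}$ is at most $H^{-1/2}$. For one system, expand the $2t$-th moment, with $t$ fixed. Each term is periodic in $m$ with period at most $L^{2t}=X^{o(1)}$. Replacing its average by its mean over a period therefore costs $O_t(H^{-t})$.

By the Chinese remainder theorem, this mean vanishes if some prime occurs exactly once. The remaining tuples contain at most $t$ distinct primes, so their total weight is $O_t(H^{-t/2})$.

Markov's inequality now bounds the failure probability for one system by $O_t(H^{-t/4})$. Take $t>4C$ and apply the union bound. ∎

**Lemma 6.** *For every $C$ there is $C'$ such that the following holds for all large $X$ and every $P$. Let $a\in\mathcal S_C(X)$, and let $v_r:\mathbb Z\to[-1,1]$ satisfy $c_{v_r}(N/r)\le H^C$ for $r\in\mathcal R$. Put*
$$\Theta=\mathbb E_{p\sim P}\mathbb E_r\langle D_pv_r,D_ra\rangle_{Y/(pr)}.$$
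*Then there is $G\in\mathcal S_{C'}(Y)$ such that, with $\Gamma$ as in Theorem 3,*
$$\mathbb E_r\langle v_r,D_rG\rangle_{Y/r}\ge\Theta-O(\sqrt\varepsilon),\tag{9}$$
$$|\langle f,G\rangle_Y|\le\Gamma+o(1).\tag{10}$$

The idea is to place $a$ on the multiples of $p$, and $v_r$ on the multiples of $r$, in a window of length $N$. Boundedly many of the $v_r$-words suffice to predict the relevant part of the $a$-words. These predictors take only polynomially many values, so Lemma 5 lets us average over the residue classes modulo $p$.

*Proof.* **Step 1: the random words.** For $p\sim P$ and $r\in\mathcal R$, define random functions on $[N]$ by
$$\alpha_p(x)=a\Big(\frac{m+x}p\Big)1_{x\equiv z_p\ (p)},\qquad\beta_r(x)=v_r\Big(\frac{m+x}r\Big)1_{x\equiv z_r\ (r)}.$$
Note that $L\le N/p\le2L$ and $pr\le N$. Put $C_3=B+2C$. For fixed $p$, the pair $(z_p,\alpha_p)$ takes at most $p\,c_a(2L)\le H^{C_3}$ values. The triple $(r,z_r,\beta_r)$ also takes at most $H^{C_3}$ values as $r$ and $m$ vary.

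Write $\mathbf E$ for expectation over $m$ and over the random primes introduced in Step 2. Every integer in $(N,Y]$ has exactly $N$ representations as $m+x$. Also $a(rn)=0$ when $prn>Y$. Hence
$$\mathbb E_{p\sim P}\mathbb E_r\ \mathbf E\ \frac{pr}N\sum_{x\in[N]}\alpha_p(x)\beta_r(x)=\Theta+O(N/Y).\tag{11}$$

**Step 2: sampling.** Fix $p\sim P$. All estimates will be uniform in $p$. Let $\Psi$ be the set of pointwise products of two possible values of $\alpha_p$, so that $|\Psi|\le H^{2C_3}$. For $\psi:[N]\to\mathbb R$, put
$$I(\psi)=\frac pN\sum_x\psi(x),\qquad I_{r,z}(\psi)=\frac{pr}N\sum_{x\equiv z\ (r)}\psi(x).$$

Each $\psi\in\Psi$ is bounded by $1$ and supported on one class modulo $p$. Thus $|I(\psi)|\le2$ and $|I_{r,z}(\psi)|\le2$. Parametrize that class, and use Parseval's identity and (B). Since $p\notin\mathcal R$, we obtain
$$\sum_{r\in\mathcal R}\frac1r\sum_{z\bmod r}|I_{r,z}(\psi)-I(\psi)|^2=\sum_{r\in\mathcal R}\sum_{h=1}^{r-1}\Big|\frac pN\sum_x\psi(x)e^{2\pi ihx/r}\Big|^2\le6.$$

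Call $(r,z)$ *bad for $\psi$* if $|I_{r,z}(\psi)-I(\psi)|>\varepsilon$. The weights in $\mathbb E_r$ are at most $1/H$, so
$$\mathbb E_r\frac{\#\{z:(r,z)\text{ is bad for }\psi\}}r\le\frac6{\varepsilon^2H}.$$
By Lemma 5, all but $o(Y)$ values of $m$ satisfy
$$\mathbb E_r1_{(r,z_r)\text{ is bad for }\psi}\le2H^{-1/8}\qquad\text{for every }\psi\in\Psi.\tag{12}$$
For such $m$, linearity gives
$$|\mathbb E_rI_{r,z_r}(\psi)-I(\psi)|\le2\varepsilon\qquad\text{for every }\psi\in\operatorname{conv}\Psi.\tag{13}$$

Choose integers $K_0>16C_3$ and $K\ge4K_0/\varepsilon$. Let $r_1,\dots,r_{2K}$ be independent of each other and of $m$, each distributed as in $\mathbb E_r$. We use the same $r_i$ for every $p$. Put
$$\sigma_i=(r_i,z_{r_i},\beta_{r_i}),\qquad I_i=I_{r_i,z_{r_i}}.$$

Given an $m$ satisfying (12), the probability that some $\psi\in\Psi$ has at least $K_0$ bad pairs $(r_i,z_{r_i})$ is at most
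$$H^{2C_3}\,4^K\,(2H^{-1/8})^{K_0}=o(1).$$
So, with probability $1-o(1)$,
$$\Big|\frac1j\sum_{i\le j}I_i(\psi)-I(\psi)\Big|\le2\varepsilon\qquad\text{for all }K\le j\le2K\text{ and }\psi\in\operatorname{conv}\Psi.\tag{14}$$

**Step 3: prediction.** Define the random functions
$$M_j=\mathbf E(\alpha_p\mid z_p,\sigma_1,\dots,\sigma_j),$$
and put $V_j=\mathbf E\,I(M_j^2)$. Each $M_j$ is a convex combination of possible values of $\alpha_p$, and it is supported on the class $z_p$. In particular, $M_j^2$ and $M_j\alpha_p$ lie in $\operatorname{conv}\Psi$. The numbers $V_j$ are nondecreasing and lie in $[0,2]$.

Let $K\le j<2K$. The joint law of $(\alpha_p,z_p,\sigma_1,\dots,\sigma_{j+1})$ is invariant under permutations of the $\sigma_i$. Hence $\mathbf E\,I_i(M_{j+1}^2)$ is the same for all $i\le j+1$. By (14),
$$\mathbf E\,I_{j+1}(M_{j+1}^2)=V_{j+1}+O(\varepsilon).$$

The functions $M_j$ and $\alpha_p$ depend only on $m,r_1,\dots,r_j$. Averaging first over $r_{j+1}$ and using (13) gives
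$$\mathbf E\,I_{j+1}(M_j^2)=V_j+O(\varepsilon).$$
In the same way,
$$\mathbf E\,I_{j+1}(M_jM_{j+1})=\mathbf E\,I_{j+1}(M_j\alpha_p)=\mathbf E\,I(M_j\alpha_p)+O(\varepsilon)=V_j+O(\varepsilon).$$
The first equality here holds because $I_{j+1}$ and $M_j$ are determined by $z_p,\sigma_1,\dots,\sigma_{j+1}$.

Combining the three estimates,
$$\mathbf E\,I_{j+1}\big((M_{j+1}-M_j)^2\big)=V_{j+1}-V_j+O(\varepsilon).\tag{15}$$
By the pigeonhole principle, we can fix one $j\in[K,2K)$, the same for all $p$, with
$$\mathbb E_{p\sim P}(V_{j+1}-V_j)\le2/K\le\varepsilon.$$

The left side of (11) equals
$$\mathbb E_{p\sim P}\mathbf E\,I_{j+1}(\alpha_p\beta_{r_{j+1}})=\mathbb E_{p\sim P}\mathbf E\,I_{j+1}(M_{j+1}\beta_{r_{j+1}}).$$
The functional $I_{j+1}$ gives mass at most $2$ to the class $z_p$. So by (15) and Cauchy–Schwarz, replacing $M_{j+1}$ by $M_j$ costs $O(\sqrt\varepsilon)$. Therefore
$$\mathbf E\ \mathbb E_r\mathbb E_{p\sim P}\ \frac{pr}N\sum_xM_j(x)\beta_r(x)=\Theta+O(\sqrt\varepsilon).\tag{16}$$

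**Step 4: averaging over residue classes.** Put $\boldsymbol\sigma=(\sigma_1,\dots,\sigma_j)$, which does not depend on $p$. Write $M_j=M_{p,z_p,\boldsymbol\sigma}$, where each $M_{p,z,\mathbf s}$ is a deterministic function on $[N]$. Set $M_{p,z,\mathbf s}=0$ if the event $(z_p,\boldsymbol\sigma)=(z,\mathbf s)$ has probability zero. Define
$$g_{p,\mathbf s}=\sum_{z\bmod p}M_{p,z,\mathbf s},\qquad g_{\mathbf s}=\mathbb E_{p\sim P}\,g_{p,\mathbf s}.$$
The summands in $g_{p,\mathbf s}$ have disjoint supports, so both functions are bounded by $1$.

For every possible value $\mathbf s$ of $\boldsymbol\sigma$ and every possible value $(r,\beta)$ of $(r,\beta_r)$, consider the system
$$\phi_p(z)=\frac{pr}N\sum_xM_{p,z,\mathbf s}(x)\beta(x)\qquad(p\sim P).$$
It satisfies $|\phi_p|\le2$ and
$$\mathbb E_{p\sim P}\,\bar\phi_p=\frac rN\sum_xg_{\mathbf s}(x)\beta(x).$$

There are at most $H^{2KC_3}$ such systems. Lemma 5 applies to all of them simultaneously, and hence to the one selected by $m$, $r$ and the $r_i$. Thus (16) becomes
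$$\mathbf E\ \mathbb E_r\ \frac rN\sum_xg_{\boldsymbol\sigma}(x)\beta_r(x)=\Theta+O(\sqrt\varepsilon).\tag{17}$$

**Step 5: construction of $G$.** Fix $r_1,\dots,r_j$ for which the remaining average in (17) is at least $\Theta-O(\sqrt\varepsilon)$. Now $\boldsymbol\sigma=\boldsymbol\sigma(m)$ depends only on $m$. For each $b\bmod N$, define
$$G_b(m+x)=g_{\boldsymbol\sigma(m)}(x)\qquad(m\equiv b\ (N),\ \ 1\le m\le Y-N,\ \ x\in[N]),$$
and put $G_b=0$ elsewhere. Then
$$\frac1N\sum_{b\bmod N}\mathbb E_r\langle v_r,D_rG_b\rangle_{Y/r}=\frac1Y\sum_{m\le Y-N}\mathbb E_r\frac rN\sum_xg_{\boldsymbol\sigma(m)}(x)\beta_r(x).$$
The omitted values of $m$ contribute $O(N/Y)=o(1)$. Hence some $G=G_b$ satisfies (9).

The sequence $G$ is supported on $[Y]$. It is a concatenation of blocks of length $N$, drawn from a set of size at most $H^{2KC_3}+1$. Therefore
$$c_G(N)\le N(H^{2KC_3}+1)^2\le H^{C'},$$
with $C'$ depending only on $C$ and $\varepsilon$. Thus $G\in\mathcal S_{C'}(Y)$.

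It remains to prove (10). We have $G=\mathbb E_{p\sim P}G^{(p)}$, where $G^{(p)}$ is built in the same way from the functions $g_{p,\mathbf s}$. If $y+p,\dots,y+kp$ lie in one block, then
$$\big(G^{(p)}(y+p),\dots,G^{(p)}(y+kp)\big)\in\operatorname{conv}\mathcal W_a(k).$$
Indeed, each $M_{p,z,\mathbf s}$, read along its residue class, is a convex combination of words of $a$, and the zero word is a word of $a$.

The points $y+p,\dots,y+kp$ lie in one block for all but a proportion $O(kP/N)=o(1)$ of $y\in[Y]$. Finally,
$$\langle f,G^{(p)}\rangle_Y=\frac1Y\sum_{y\le Y}\frac1k\sum_{i=1}^kf(y+ip)G^{(p)}(y+ip)+o(1).$$
Taking absolute values and averaging over $p$ gives (10). ∎

### 3.4. Proof of Theorem 3

Changing the sign of $a$ if necessary, assume $\langle f,a\rangle_X\ge0$. Take $C_1$ from Lemma 4 and put $C=\max(C_0,C_1)$. Take $C'$ from Lemma 6. Apply Lemma 4 with $C_2=\max(C',3C)$ to obtain, for infinitely many $X$, the number $P$ and the sequences $v_r$. Then apply Lemma 6 to obtain $G$.

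By (4), $D_ra\in\mathcal S_{C_2}(Y/(pr))$ for $p\sim P$. Put $\kappa=\mathbb E_{p\sim P}\,p/(2P)\in[1/2,1]$. The second estimate in (7), followed by (2), gives
$$\Theta=-\kappa\,\mathbb E_r\langle f,D_ra\rangle_{X/r}+O(\varepsilon)=\kappa\langle f,a\rangle_X+O(\varepsilon).$$

Also $D_rG\in\mathcal S_{C_2}(Y/r)$. The first estimate in (7), followed by (2), gives
$$\mathbb E_r\langle v_r,D_rG\rangle_{Y/r}=-\langle f,G\rangle_Y+O(\varepsilon).$$
Together with (9) and (10), these yield $\kappa\langle f,a\rangle_X\le\Gamma+O(\sqrt\varepsilon)$. ∎

## 4. Progressions with prime difference

The next lemma is a routine consequence of (C), (D) and (E).

**Lemma 7.** *Fix $\theta>0$ and positive integers $h_1<\dots<h_t$, with $t\ge1$. As $Y\to\infty$, uniformly for integers $Y^\theta\le Q\le Y^{1/2}$,*
$$\frac1Q\sum_{d\le Q}\Lambda(d)\,\frac1Y\sum_{y\le Y}\prod_{i=1}^tf(y+h_id)=o(1).\tag{18}$$

*Proof.* Implied constants here may depend on the $h_i$. Call the inner average $\rho(d)$. For any weight $w$, shifting $y$ gives
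$$\frac1Q\sum_{d\le Q}w(d)\rho(d)=\frac1Y\sum_{y\le Y}\frac1{Q^2}\sum_{x,d\le Q}w(d)\prod_if\big(y+x+(h_i-h_1)d\big)+O\Big(\frac1Y\sum_{d\le Q}|w(d)|\Big).$$

Embed the inner sum in $\mathbb Z/q\mathbb Z$, where $q$ is a prime in $(4h_tQ,8h_tQ]$. Absorb the restriction $d\in[Q]$ into $w$, and the restriction $x\in[Q]$ into the factor with $i=1$. There is no wraparound. The forms $d$ and $x+(h_i-h_1)d$ are pairwise independent.

Put $s=t+2$. By (C), the average over $x,d$ is $O(\|w\|_{U^s[Q]})$. If $|w|\le1$, it is also $O(\|f(y+\cdot)\|_{U^s[Q]})$.

For fixed $z$, the weight $\Lambda_z$ is bounded, so the second bound and (D) show that it contributes $o(1)$. The first bound and (E) show that the contribution of $\Lambda-\Lambda_z$ has arbitrarily small upper limit when $z$ is large. ∎

We now choose $H$. By Lemma 7, there are increasing integers $X_j\ge j^j$ such that the left side of (18) is at most $1/j$ in absolute value whenever
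$$X\ge X_j,\qquad h_t\le j,\qquad X^{1/j}\le Q\le X,\qquad Y=QX.$$
For $X_j\le X<X_{j+1}$, let $H(X)$ be the least power of two that is at least $X^{1/j}$.

Then $H\to\infty$ and $H=X^{o(1)}$. For every fixed tuple $(h_i)$, estimate (18) holds uniformly for $H\le Q\le X$ and $Y=QX$.

**Lemma 8.** *With this choice of $H$, fix $k$ and $0<\delta<1/2$. If $2c_a(k)\le e^{\delta^2k}$, then the quantity $\Gamma$ in Theorem 3 is $O(\delta)$ for large $X$.*

*Proof.* Choose $y$ uniformly in $[Y]$. Independently choose $d\le2P$ with probability proportional to $\Lambda(d)$. Expanding the product and applying (18) with $Q=2P$ gives
$$\mathbf E\prod_{i=1}^k\big(1+\delta w_if(y+id)\big)=1+o(1),$$
uniformly in $w\in[-1,1]^k$.

Put $U=\max_{w\in\mathcal W_a(k)}\big|\sum_iw_if(y+id)\big|$. For $|x|\le1/2$ we have $e^x\le e^{x^2}(1+x)$. Jensen's inequality and summation over the words $\pm w$ give
$$e^{\delta\mathbf EU}\le\mathbf Ee^{\delta U}\le2c_a(k)e^{\delta^2k}(1+o(1))\le e^{2\delta^2k}(1+o(1)).$$
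Thus $\mathbf EU/k\le2\delta+o(1)$.

By Chebyshev's estimates, the weights in $\mathbb E_{p\sim P}$ are at most an absolute constant times the corresponding probabilities for $d$. Since $U\ge0$, the lemma follows. ∎

## 5. Proof of Theorem 1

Property (P) is preserved by scaling, by taking real and imaginary parts, and by finite unions. So we may assume that $\mathcal A$ is $[-1,1]$-valued, that $\mathcal A=-\mathcal A$, and that $0\in\mathcal A$.

**Claim.** *Fix $0<\theta<1$. Then $\langle f,b\rangle_X=o(1)$, uniformly over all sequences $b$ on $[X]$ that are concatenations of at most $X^{1-\theta}$ words of $\mathcal A$.*

Suppose instead that $|\langle f,b_X\rangle_X|\ge\tau>0$ for infinitely many $X$, and restrict to these $X$. Fix a small $\delta>0$. By (P), we can fix a power of two $k$ with
$$2k\big(\operatorname{cov}(k,\delta)+1\big)^2\le e^{\delta^2k}.$$
Take $H$ from §4, take $B=B(\delta^2)$ from Theorem 3, and put $L=H^B$. For large $X$, $k$ divides $L$.

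For $n\in\{k,L\}$, choose a set $W_n$ of at most $\operatorname{cov}(n,\delta)$ words of $\mathcal A$ such that every word of length $n$ is within $\delta$ of one of them. Split $[X]$ into consecutive blocks of length $L$, and modify $b_X$ as follows.

1. Replace by zero the last incomplete block and every block that meets two words of the concatenation. This affects at most $(X^{1-\theta}+1)L=o(X)$ positions.
2. Replace each remaining block by a member of $W_L$ within distance $\delta$.
3. Split these blocks into pieces of length $k$. Replace each piece by a member of $W_k$ within distance $\delta$, using a rule that depends only on the piece.

Extend the resulting sequence $a$ by zero. Then
$$|\langle f,a\rangle_X|\ge\tau-2\delta-o(1),$$
and
$$c_a(L)\le L\big(\operatorname{cov}(L,\delta)+1\big)^2,\qquad c_a(k)\le k\big(\operatorname{cov}(k,\delta)+1\big)^2.$$

By (P), $c_a(L)\le H^{C_0}$ for some fixed $C_0$. Theorem 3 and Lemma 8 therefore give $|\langle f,a\rangle_X|\ll\delta$ for infinitely many of our $X$. Hence $\tau\ll\delta$, with an absolute constant. Taking $\delta$ small gives a contradiction and proves the Claim.

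The first assertion of Theorem 1 is the case of a single word.

For the second assertion, choose for each $m\le X$ a sequence $a_m\in\mathcal A$ with
$$\sum_{n\le J}f(m+n)a_m(n)\ge\frac12\sup_{a\in\mathcal A}\Big|\sum_{n\le J}f(m+n)a(n)\Big|.$$
Let $m$ range over one residue class modulo $J$. Place the word $(a_m(n))_{n\le J}$ on $m+[J]$, and fill the rest of $[2X]$ with zeros. The result is a concatenation of at most $X/J+3\le(2X)^{1-\theta/2}$ words.

By the Claim, the sum of the left sides over this residue class is $o(X)$, uniformly in the class and in $J$. Sum over the $J$ classes and divide by $XJ$. ∎

## 6. Proof of Corollary 2

For a map $T$, let $\mathcal B$ be the set of bounded functions $F$ for which $\mathcal A_F$ satisfies (P). Intersecting covers shows that $\mathcal B$ is an algebra. It is closed in the seminorm
$$\|F\|_*=\limsup_{n\to\infty}\ \sup_x\frac1n\sum_{i\le n}|F(T^ix)|\le\|F\|_\infty.$$
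Indeed, if $\|F-F'\|_*<\delta$, then for large $n$,
$$\operatorname{cov}_{\mathcal A_F}(n,3\delta)\le\operatorname{cov}_{\mathcal A_{F'}}(n,\delta).\tag{19}$$

**Item 1.** A function of finitely many coordinates produces polynomially many words, and such functions are uniformly dense. Morphic sequences have $O(n^2)$ words of length $n$ [AS, Corollary 10.4.9].

**Item 2.** Let $F$ be a step function. The discontinuities of $F$ and $T$ have $O_{F,T}(n)$ preimages under $T^0,\dots,T^n$. The word $(F(T^ix))_{i\le n}$ is constant between consecutive preimages, so there are $O_{F,T}(n)$ words. Continuous functions are uniform limits of step functions.

**Item 3.** Cover the space by polynomially many sets of diameter at most $n^{-(C+1)/\gamma}$. Points in the same set stay within $C/n$ of each other for $n$ steps. Uniform continuity of $F$ gives (P).

For the skew products, let $\gamma_0\le1$ be a common Hölder exponent. The $i$-th coordinate of $T^nx$, for $i\ge2$, is $x_i$ plus a sum of $n$ values of $h_{i-1}$ on earlier coordinates. By induction on $i$, the first $i$ coordinates of $T^nx$ and $T^ny$ differ by $O_T\big(n^{i-1}d(x,y)^{\gamma_0^{\,i-1}}\big)$.

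**Item 4.** Equicontinuous systems have bounded covering numbers. The assertion for factors is immediate, and the assertion for products follows from Stone–Weierstrass.

Let $\pi$ be a topological factor map between uniquely ergodic systems that is also a measure isomorphism. Let $\nu$ be the invariant measure of the extension. As in [DK], for each continuous $F$ on the extension and each $\delta>0$, there is a continuous $F'$ on the factor with
$$\int|F-F'\circ\pi|\,d\nu<\delta.$$
Unique ergodicity gives $\|F-F'\circ\pi\|_*<\delta$, so (19) applies. If the factor is equicontinuous, this also shows that the covering numbers are bounded, as stated in §1. ∎
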